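\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\oX}{\overline X}
\newcommand{\del}{\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\lk}{\operatorname{lk}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
\title{Self-dual Einstein metrics and normal surface singularities}
\author{Claude}
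\date{Autonomous unpublished manuscript}

\begin{abstract}
Calderbank and Singer showed that a resolution $X$ of a cyclic quotient
singularity carries a complete self-dual Einstein metric of negative scalar
curvature if $c_1(X)<0$. We prove this for every normal complex surface
singularity. No symmetry is assumed, and the exceptional curves may have any
genus and any singularities. The metrics are asymptotically hyperbolic.
Without the condition on $c_1$ we obtain orbifold metrics with rational double
points.

The proof cuts $X$ into pieces with different circle actions, solves an
equation of Monge--Amp\`ere type on each piece, and glues the solutions along
cusps.
\end{abstract}
\maketitle

\section{Introduction and main theorems}

Let $X$ be the minimal resolution of a normal complex surface singularity,
with exceptional divisor $E$. We take $X$ to be a regular neighbourhood of
$E$, so it is the interior of a compact $4$-manifold $\oX$ bounded by the
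link. Each component $C$ of $E$ has $K_X\cdot C\geq0$, with equality exactly
when $C$ is a smooth rational $(-2)$-curve. We write $c_1(X)<0$ when all these
numbers are positive. A non-minimal resolution never has this property.

For cyclic quotient singularities with $c_1(X)<0$, Calderbank and
Singer~\cite{CS} constructed complete self-dual Einstein (SDE) metrics $g$ of
negative scalar curvature on $X$. These are \emph{asymptotically hyperbolic}
(AH): if $u$ is a defining function for $\del\oX$, then $u^2g$ extends to a
smooth metric on $\oX$. They noted the analogy with the Aubin--Yau theorem,
and asked how far the condition on $c_1$ is tied to torus symmetry. Our main
result is that the condition is always sufficient.

\begin{result}\label{thma}
Let $X$ be a resolution of a normal complex surface singularity, and suppose
that $c_1(X)<0$. Then $X$ admits a complete, asymptotically hyperbolic,
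self-dual Einstein metric of negative scalar curvature.
\end{result}

By Grauert's criterion~\cite{Gr}, any connected configuration of compact
curves with negative definite intersection matrix is exceptional.
Theorem~\ref{thma} therefore covers every connected negative definite plumbing
of holomorphic line bundles in which no sphere has self-intersection $-1$ or
$-2$. The graph may have cycles and any number of branch points, whereas
\cite{CS} treats chains of spheres. The theorem also covers configurations
with cusps, tangencies and worse singularities. In general the link is not
Seifert fibred.

In K\"ahler--Einstein geometry one deals with $(-2)$-curves by contracting
them. The same works here, and gives a statement with no hypothesis on the
singularity.

\begin{result}\label{thmb}
Let $X$ be the minimal resolution of any normal complex surface singularity.
Then there is an asymptotically hyperbolic SDE orbifold whose singular points
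are the rational double points obtained by contracting the $(-2)$-curves of
$X$, and whose minimal resolution is diffeomorphic to $X$.
\end{result}

The metrics of~\cite{CS} generalize those of Pedersen~\cite{Pe} and rest on
the toric ansatz of Calderbank and Pedersen~\cite{CP}. The classification of
toric examples is taken up in~\cite{ALR}. With one Killing field the SDE
equation reduces to the $SU(\infty)$ Toda equation (see~\cite{To}). By solving
a Dirichlet problem for it, Li and Liu~\cite{LL} obtained AH SDE metrics on
line bundles over curves of positive genus, and Chang and Liu~\cite{CL} treated
the ball and line bundles over the sphere. Li and Liu also constructed examples
with cusps~\cite{LL2}. Without symmetry, Biquard~\cite{Bi} described the SDE
deformations of the hyperbolic ball.

We do not prove the converse of Theorem~\ref{thma}. It holds for toric
metrics~\cite{CS}. For general metrics, an embedded sphere of self-intersection
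$-1$ or $-2$ cannot be minimal~\cite{FP}, but we have not been able to exclude
such spheres altogether. Our metrics are not explicit, and we claim no
compatibility with the complex structure of $X$.

\vspace{5pt}
The proof has three parts. In \S\ref{s:top} we cut $\oX$ along solid tori into
\emph{blocks}, each with its own holomorphic circle action, and move handles
between them until the canonical class is positive on every block. After some
local calculations in \S\ref{s:loc}, we solve Przanowski's equation~\cite{Pr}
on each block in \S\ref{s:block}, by a method modelled on that of Cheng and
Yau~\cite{CY}. The solid tori become cusps, all with the same local model. In
\S\ref{s:glue} we join the cusps in pairs. For this we describe SDE metrics by
$SO(3)$-connections~\cite{CJD,Fi} with a pole on the boundary, as
in~\cite{Fi2}. Their equation is regular up to the boundary, and unique
continuation shows that the gluing is unobstructed. Theorem~\ref{thmb} is
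proved in \S\ref{s:orb}.

\subsection*{A note on orientations}
All calculations use the complex orientation, for which our metrics have
$W^+=0$. Following~\cite{CS} we call them self-dual, which refers to the
opposite orientation. We write $dd^c=2\ddb$.

\section{Blocks and their topology}\label{s:top}

\subsection{Blocks}\label{ss:blocks}
An action of $\C^\times$ has \emph{weights} $(a,b)$ in coordinates $(x,y)$ if
its holomorphic generator is $V=ax\del_x+by\del_y$. We put $\xi=V+\overline
V$, so that $J\xi$ generates the circle action. A \emph{seed} is one of the
following:
\begin{itemize}
\item a \emph{point seed}: $\C^2$ with coprime weights $p,q\geq1$;
\item a \emph{cable seed}: $\C^\times\times\C$ with coprime weights $(p,q)$,
where $p\geq1$;
\item a \emph{curve seed}: a holomorphic line bundle over a compact Riemann
surface, with finitely many fibres deleted and with the scalar action.
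\end{itemize}

Mark finitely many non-constant orbits in a seed. An invariant neighbourhood of
a marked orbit can be identified with one of $\{y=0\}$ in $\C^\times\times\C$,
with weights $(a,b)$, where $-a$ is the order of the stabilizer. Replacing $y$
by $x^ky$ changes $b$ by $ka$. If $b>0$ we may \emph{prolong} the orbit by
adjoining the line $\{x=0\}$. The orbit then terminates at a \emph{hyperbolic}
fixed point, and its mark passes to the new orbit $\{x=0,\,y\neq0\}$.

Let $S$ be the result of finitely many prolongations. Its \emph{core} $Z$
consists of the fixed points and all orbits which carry or have carried a mark.
The irreducible curves in $Z$ are the \emph{core curves}. We distinguish three
kinds of \emph{end}, each situated at $x\to0$ in a chart $(x,y)$ with weights
$(a,b)$.
\begin{itemize}
\item Each marked orbit has an \emph{outgoing} end, with a chart as above
($a<0$).
\item Each deleted fibre gives a \emph{neutral} end, whose chart is a local
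trivialization of the line bundle ($a=0$, $b=1$).
\item A cable seed has one \emph{incoming} end, whose chart is the seed itself
($a>0$).
\end{itemize}
The quotient $\Sigma=(S\smallsetminus Z)/\C^\times$ is a compact orbifold
Riemann surface with one puncture for each end. We allow $x$ and $y$ to be
multiplied by invariant functions which are holomorphic and nonzero at the
puncture. This has no effect on prolongations.

A \emph{slope} for an end $e$ is a real number $\alpha$ such that
$\mu_e:=a\alpha+b>0$. It becomes $\alpha-k$ when $y$ is replaced by $x^ky$. Put
\[
s=-\log|x|,\qquad \sigma_e=\mu_e^{-1}\log(|x|^\alpha|y|),\qquad
s_e=s+a\sigma_e .
\]
Then $\xi\sigma_e=1$, while $s_e$ is invariant, harmonic on $\Sigma$, and tends
to $+\infty$ at the puncture.

\subsubsection{Definition}
A \emph{block} is such a surface $S$, with a slope at each end, for which there
is a smooth circle-invariant function $\sigma_0$ on $S\smallsetminus Z$ such
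that $\xi\sigma_0=1$, each $\sigma_0-\sigma_e$ extends harmonically over its
puncture, and $\int_\Sigma dd^c\sigma_0>0$.

\vspace{5pt}
By solving Poisson's equation on $\Sigma$ we may assume $dd^c\sigma_0\geq0$.
Since $\sigma_0\to-\infty$ at $Z$, it is then plurisubharmonic on $S$.

The \emph{height} of an end is $\mu_e$, and the height of a fixed point is the
sum of its weights. The \emph{area} of a core curve is defined as follows. If
an orbit with stabilizer of order $k$ flows under $\xi$ from height $\mu_-$ to
height $\mu_+$, its area is $(\mu_+-\mu_-)/k$. The fixed curve $C^\circ$ in a
curve seed of degree $d$ has
\begin{equation}\label{e:area}
\area(C^\circ)=-\chi(C^\circ)-d-\textstyle\sum\alpha,
\end{equation}
where the sum is over the neutral ends. We shall see in \S\ref{ss:adm} that the
area is the degree of the canonical bundle.

Now consider a cable block with incoming end $e$. A core orbit $O$ in the seed
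has \emph{winding number} $w(O)=1$ if it is the axis $\{y=0\}$, and $w(O)=p$
otherwise. Its \emph{share} $\sh(O)$ is $\mu_e$ times the Lelong number of
$\sigma_0$ along $O$.

\begin{lem}\label{l:share}
We have $\sum_O w(O)\sh(O)<1$. If $O$ runs to an outgoing end $e'$, then
$\sh(O)=\mu_e/\mu_{e'}$, and so $\area(O)>0$. If $O$ terminates at a fixed
point with weights $(-1,n)$, then $\sh(O)\geq\mu_e/n$.
\end{lem}

\subsubsection{Proof}
On the line $x=1$ of the seed, $\sigma_0$ is subharmonic and grows like
$\mu_e^{-1}\log|y|$. So its Riesz mass is $1/\mu_e$. Some of this mass lies off
the core, and $O$ meets the line $w(O)$ times. This proves the inequality. The
second assertion follows from the formula for $\sigma_{e'}$. For the third, use
the chart at the fixed point. There
$\sigma_0(1,y)=\frac1n\log|y|+\sigma_0(|y|^{1/n},y/|y|)$, and the last term is
bounded above as $y\to0$.\qed

\subsection{Assemblies and transfers}\label{ss:transfer}
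Choose a positive $2$-form on $\Sigma$ which has the same integral as
$dd^c\sigma_0$ and equals $-\mu_e^{-1}dd^c\log s_e$ near each puncture. It is
$dd^c\sigma$, where $\sigma-\sigma_0$ is invariant and
$\sigma-\sigma_e+\mu_e^{-1}\log s_e$ is harmonic across the puncture. The
latter function is a constant plus a term exponentially small in $s_e$. We can
cut off that term without losing positivity, and absorb the constant by
rescaling $x$ and $y$. Thus
\begin{equation}\label{e:sigma}
\sigma=\sigma_e-\mu_e^{-1}\log s_e\qquad\text{for large }s_e.
\end{equation}
The \emph{domain} of the block is $B=\{\sigma\leq0\}\supset Z$. Its boundary is
strictly pseudoconvex and transverse to $\xi$. By \eqref{e:sigma} and the
maximum principle in $y$, it is given far out in each end by
\begin{equation}\label{e:cusp}
|x|^\alpha|y|\leq\varrho(s),\qquad \varrho(s)=s+O(\log s).
\end{equation}
Removing the part $s>R$ of each end leaves a compact manifold with corners, the
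\emph{truncated block}. It has a face $S^1\times D^2$ for each end, with
coordinates $\arg x$ and $y$ (rescaled). Up to diffeomorphism it does not
depend on $R$ or $\sigma$.

An \emph{assembly} is a finite set of blocks whose ends are paired, with charts
in which paired ends have opposite slopes. It defines a compact $4$-manifold:
glue the truncated blocks along paired faces by $(\arg x,y)\mapsto(-\arg x,y)$.

We need one operation on assemblies. Suppose that the seed of a block lies in
an invariant copy of $\C^2\subset S$, with linear action in coordinates
$(z_1,z_2)$. Suppose that $O=\{z_2=0\}$ is a core curve and that $(1/z_1,z_2)$
is a chart for an end $e$, of slope $-r$. On the line $z_2=1$ the function
$\sigma_0$ is subharmonic and non-constant, and equals
$(r/\mu_e)\log|z_1|+O(1)$ at infinity. From this and the definition of area,
\begin{equation}\label{e:r}
r>0,\qquad\area(O)=r-1.
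\end{equation}
The partner of $e$ has a chart $(x,y)$ with slope $r$ and weights $(a,b)$.
Assume that $b>0$, which is automatic unless the partner is incoming. The
\emph{transfer} of $O$ consists of two changes.
\begin{itemize}
\item Delete $O$ from the first block. What remains is a cable block with seed
$\{z_2\neq0\}$. Its incoming end has chart $(z_2,z_1)$, slope $1/r$ and height
$\mu_e/r$.
\item Adjoin the line $\{x=0\}$ to the second block and mark it. This prolongs
an orbit, restores a deleted fibre, or turns a cable seed into a point seed.
The new outgoing end has chart $(1/y,x)$ and slope $-1/r$, and the new core
curve has area $1/r-1$.
\end{itemize}
In neither block do $S\smallsetminus Z$ and $\sigma_0$ change, so we again have
an assembly.

\emph{A transfer does not change the $4$-manifold.} Indeed, consider the bidisc
in $\C^2$ whose distinguished boundary is the corner torus of the end $e$. By
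the maximum principle it lies in the first truncated block, and its removal
leaves the new truncated cable block. In the same way the second truncated
block gains a bidisc, attached with the same framing. So a single handle has
been reassigned from one piece to the other.

\subsection{Decomposition of a resolution}

\begin{prop}\label{p:dec}
Let $X$ be the minimal resolution of a normal surface singularity. Then $\oX$
is diffeomorphic to the manifold of an assembly in which every non-compact core
curve has positive area, and every compact core curve is homologous to a
component $C$ of $E$ and has area $K_X\cdot C$.
\end{prop}

The proof occupies the rest of this section.

\subsubsection{The initial assembly}\label{sss:init}
The manifold $\oX$ is the union of small balls around the singular points of
$E$ and disc bundles over the rest of $E$. By Puiseux expansion, the link of $E$
in the boundary of each ball is obtained from an unknot by finitely many
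\emph{positive cablings} \cite[Appendix to Chapter~I]{EN}. In such a cabling a
knot is given a tubular neighbourhood $S^1\times D^2$ with the Seifert framing,
and is replaced by finitely many orbits of a circle action with coprime weights
$p,q\geq1$.

For the unknot take a point seed with weights $(1,1)$ and one marked orbit. For
each cabling take the corresponding cable seed with those orbits marked, and
pair its incoming end with the outgoing end of the knot being cabled. Once
truncated, a cable block without prolongations is a collar on its incoming
face. So these pieces make up the ball.

For each component $C$ take a curve seed over its normalization, with one
deleted fibre for each branch of $C$ at a singular point of $E$. Give it degree
\[
d_C=C^2-\textstyle\sum b\cdot b',
\]
the sum being over ordered pairs of distinct branches of $C$ at a common point.
This is the normal Euler number relative to the Seifert framings. Pairing each
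neutral end with the outgoing end of its branch therefore gives $\oX$.

We must now choose slopes. Since the intersection form is negative definite,
there are positive integers $m_C$ such that $D=\sum m_CC$ has $D\cdot C<0$ for
all $C$. In each small sphere, give the link of a branch of $C$ the weight
$m_C$. Add one auxiliary generic orbit in each point or cable piece, with a
small positive weight. Take this weight irrational in the point piece and
rational in the others. Let $\lk$ denote linking number with the resulting
weighted link. For each knot in the construction let $\mathfrak m$ and
$\mathfrak l$ be the meridian and Seifert longitude of its solid torus, and put
\[
r=\lk(\mathfrak l)/\lk(\mathfrak m).
\]
Both numbers are positive because the cablings are positive. The irrational
weight contributes to the numerator only, so $r$ is irrational. Give the
outgoing end of the knot slope $-r$ and its partner slope $r$, in the Seifert
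framing.

Each piece is now a block. In a point or cable seed, let $f$ be the product of
the equations of the marked and auxiliary orbits, each raised to the value of
$\lk$ on its meridian. In a cable seed include the factor $x^{\lk(\mathfrak
l)}$ for the incoming longitude. The periods of $d\arg f/2\pi$ agree with $\lk$
on generators, hence on all loops. So $\log|f|/\deg f$ has the required form at
every end, and
\begin{equation}\label{e:height}
\mu_e=\deg f/\lk(\mathfrak m).
\end{equation}
Smoothing its pole on the auxiliary orbit gives $\sigma_0$. For a curve seed,
$\sigma_0$ is the logarithm of a hermitian norm, and \eqref{e:height} holds
with $m_C$ in place of $\deg f$. Here
\begin{equation}\label{e:excess}
\frac1{2\pi}\int_\Sigma dd^c\sigma_0=-d_C-\sum_{b\subset C}r_b>0,
\end{equation}
because this number tends to $-D\cdot C/m_C$ as the auxiliary weights tend to
zero.

\subsubsection{Moving the point blocks}\label{sss:point}
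Use Seifert framings in a point or cable block with weights $(p,q)$. An end
with parameter $r$ has height
\begin{equation}\label{e:heights}
\begin{cases}
pr+q&\text{if it is incoming, or outgoing along the first axis,}\\
r+pq&\text{if it is outgoing along an orbit which is not an axis.}
\end{cases}
\end{equation}
A marked orbit in a point block therefore has area $r-1+2\delta$, where
$\delta$ is the genus of its knot: $2\delta=0$ for an axis and
$2\delta=(p-1)(q-1)$ otherwise.

If this area is negative, then $\delta=0$. After an equivariant change of
coordinates the orbit is an axis, and we transfer it. If the partner is a cable
block, it becomes the new point block. If the partner is a curve block, one of
its fibres is restored and the point block disappears. In both cases an
unknotted solid torus has been exchanged for its complement, $r$ has become
$1/r$, and all cablings are still positive. The new core curve has positive
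area, so the point block never moves back. As it moves in a finite tree, the
process stops.

At this stage there are no hyperbolic points, and the following hold.
\begin{enumerate}
\item All slopes are irrational, and exactly one end in each pair is outgoing.
\item Every incoming end has height greater than $1$, by \eqref{e:heights}.
\item Every core curve from a fixed point to an outgoing end has positive area.
\item A compact fixed curve has area $K_X\cdot C$. A non-compact fixed curve
has positive area unless it is a \emph{fixed disc}, that is, a copy of $\C$.
\end{enumerate}
For (4), note that fibres have been restored only at unknotted, hence smooth,
branches. The compact case is then the adjunction formula. The other case
follows from \eqref{e:area} and \eqref{e:excess}.

A cable block, or a curve block with a fixed disc, has exactly one end which is
not outgoing. Call this its \emph{entry}, and call the block on the other side
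its \emph{predecessor}. By Lemma~\ref{l:share} and (3), the entry is lower than
the other ends of its block. By \eqref{e:height} it has the largest value of
$\lk(\mathfrak m)$. Hence the predecessor relation has no cycles.

\subsubsection{Moving the hyperbolic points}\label{sss:hyp}
We now transfer, for as long as possible, core curves of negative area of the
following kinds:
\begin{itemize}
\item[(a)] a fixed disc;
\item[(b)] an orbit of winding number one from an incoming end to a hyperbolic
point.
\end{itemize}
In case (a) the seed is $\C^2$ with weights $(0,1)$, and it becomes a cable
seed with weights $(1,0)$. In case (b) we may take the orbit to be the axis,
using $y\mapsto y-cx^q$ if $p=1$. The seed and the first prolongation of its
axis then form $\C^2$ with weights $(-p,n)$, and the new seed has weights
$(n,-p)$. In both cases $r<1$, so the height of the entry increases and
(1)--(4) persist. In case (b) we have $n=\mu_e+pr>1$. Hence
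\begin{equation}\label{e:stuck}
\text{after a transfer of type (b), only the new axis has winding number one.}
\end{equation}
Each transfer removes a fixed disc or moves a hyperbolic point to the
predecessor of its block. So the process stops.

At the end, curves of kinds (a) and (b) have positive area, since $r-1$ is
irrational. In view of (3), (4) and Lemma~\ref{l:share}, the only non-compact
core curves left to consider run from an incoming end $e$ to a hyperbolic point
and have winding number at least $2$. Such an orbit has trivial stabilizer, so
the point has weights $(-1,n)$. Lemma~\ref{l:share} gives $n>2\mu_e$, and the
area is $n-1-\mu_e>\mu_e-1>0$.

\subsubsection{The compact core curves}\label{sss:thread}
To each fixed disc or hyperbolic point we attach a \emph{thread}. Begin with the
disc, or with the orbit which terminates at the point. If this curve goes out
through the entry of its block with winding number one (as a disc does),
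continue along the marked orbit of the partner end, and repeat. The thread is
\emph{closed} if it arrives at a fixed point, and \emph{open} if it is stopped
by a larger winding number. A closed thread defines a homology class. Its area
is the sum of the areas of its pieces.

At the end of \S\ref{sss:point}, a closed thread starts with the fixed disc of
a rational component $C$, and is homologous to $C$. Let $b$ be the branch at
the entry. The disc has area $-1-d_C-r_b$. By \eqref{e:heights}, each orbit in
a cable block contributes $r_{\rm out}-r_{\rm in}$. The last orbit contributes
$r-1+2\delta$, and its knot is isotopic to that of $b$, so $\delta$ is the
delta-invariant of $b$. All other branches of $C$ are smooth. By the adjunction
formula the total is
\[
-2-d_C+2\delta=K_X\cdot C.
\]

Now consider a transfer of type (a) or (b). The thread of the transferred curve
loses a piece of area $r-1$, and the area of its next piece changes by $r-1$.
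It becomes the thread of the new hyperbolic point. A thread which stopped at a
fixed point on the transferred curve loses area $1/r-1$ from its last piece,
and gains the new core curve, of area $1/r-1$. Homology classes are unchanged.
Any other thread through this entry becomes open, by \eqref{e:stuck}, and open
threads remain open for the same reason.

Thus every closed thread is always homologous to some $C$ and has area
$K_X\cdot C$. A compact core curve which is not fixed terminates at a
hyperbolic point, and is itself a closed thread. With (4), this proves
Proposition~\ref{p:dec}.\qed

\section{Local constructions of SDE metrics}\label{s:loc}

\subsection{Connections with a pole}\label{ss:pole}
Write an $SO(3)$-connection locally as $A=(A_1,A_2,A_3)$, with curvature
$F_1=dA_1+A_2\wedge A_3$ and so on cyclically. The following is due to
Pleba\'nski and to Capovilla, Jacobson and Dell~\cite{CJD}; see
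\cite[Theorem~2.1]{Fi}.

\begin{thm}\label{t:cjd}
Suppose that $F_i\wedge F_j=2\delta_{ij}\,\mathrm{vol}$ for a volume form
$\mathrm{vol}$. Then the metric with this volume form for which the $F_i$ span
$\Lambda^+$ is Einstein, with $W^+=0$ and nonzero scalar curvature.
\end{thm}

On a manifold with boundary defining function $u$, we say that $A$ has a
\emph{definite pole} if $b=uA$ is smooth up to the boundary and the matrix
$(\Phi_i\wedge\Phi_j)$, where $\Phi=u^2F$, is positive definite everywhere. We
have
\[
\Phi_i=\Theta_i+u\,db_i,\qquad \Theta_1=-du\wedge b_1+b_2\wedge b_3,\quad
\text{and cyclically.}
\]
For \emph{every} $b$, $\Theta_i\wedge\Theta_j=-2\delta_{ij}\,du\wedge b_1\wedge
b_2\wedge b_3$. So if $(\cdot)_0$ denotes the symmetric trace-free part, then
\begin{equation}\label{e:E}
\cE(A):=u^{-1}(\Phi_i\wedge\Phi_j)_0=(2\Theta_i\wedge db_j+u\,db_i\wedge db_j)_0
\end{equation}
is a polynomial in $b$ and $db$ with coefficients smooth up to the boundary.

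If $A$ has a definite pole and $\cE(A)=0$, then Theorem~\ref{t:cjd} gives an
SDE metric $g$, and $u^2g$ is the smooth metric determined by $\Phi$. On a
compact manifold with boundary, $g$ is therefore AH. In particular it is
complete and its scalar curvature is negative.

\subsection{Przanowski's equation}\label{ss:prz}
On a complex surface with a $\C^\times$-action, let $\nu$ be a
circle-invariant volume form. In holomorphic coordinates write $\nu=e^\phi\,dV$,
where $dV=\frac14\Omega\wedge\overline\Omega$ and $\Omega$ is the coordinate
$2$-form. We regard $\rho=\nu^{-1/2}$ as a density, given in coordinates by
$e^{-\phi/2}$. A prime on a density denotes $\cL_\xi$. Put
\[
\mu=-\rho'/\rho=V\phi+\operatorname{div}V,\quad \eta=\ddb\phi,\quad
\theta=e^{\phi/2}\iota_V\Omega,\quad \chi=\tfrac i2\theta\wedge\bar\theta.
\]
At a fixed point $\mu$ is the height. One has $\eta(\xi,J\xi)=\xi\mu$,
$\eta\wedge\chi=(\xi\mu)\nu$ and $\rho''=(\mu^2-\xi\mu)\rho$. The density
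\[
\cJ(\rho):=\tfrac12\rho^3\eta^2
=2\rho(\ddb\rho)^2-4\,i\del\rho\wedge\bar\del\rho\wedge\ddb\rho
\]
is a constant multiple of Fefferman's operator~\cite{Fe}. For any function $G$
these identities give
\begin{equation}\label{e:MA}
\cJ(\rho)=e^G\rho''\quad\Longleftrightarrow\quad
\tfrac12\omega^2=e^G\mu^2\nu,\qquad\text{where }\omega=\eta+e^G\chi.
\end{equation}
For $G=0$ this is the circle-invariant case of Przanowski's equation~\cite{Pr}.
The first form has the advantage of making sense where $\rho=0$.

\begin{lem}\label{l:conn}
Suppose that $\rho$ is smooth up to the boundary and vanishes exactly there,
that $\rho'<0$, and that $\cJ(\rho)=\rho''$. Then
\[
A_1=\tfrac12d^c\phi,\qquad A_2+iA_3=\theta
\]
defines a connection with a definite pole, and $\cE(A)=0$. It is unchanged when
$V$ and $\rho$ are multiplied by the same positive constant.
\end{lem}

\subsubsection{Proof}
Replacing $\Omega$ by $f\Omega$ multiplies $\theta$ by $f/|f|$ and subtracts
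$d\arg f$ from $A_1$, which is a gauge transformation. Clearly $\rho A$ is
smooth. We compute
\[
F_1=\eta+\chi,\qquad
F_2+iF_3=d\theta+iA_1\wedge\theta=\mu e^{\phi/2}\Omega .
\]
By \eqref{e:MA}, $F_i\wedge F_j=2\delta_{ij}\mu^2\nu$. Finally
$\rho^4\mu^2\nu=(\rho')^2dV$ is nowhere zero.\qed

\subsection{A Legendre transform}\label{ss:leg}
Where $\xi\neq0$, take holomorphic coordinates $(\tau+i\vartheta,w)$ with
$\xi=\del_\tau$. Let $\nabla$ and $\Delta$ be the euclidean operators in $w$,
and suppose that $P:=-\rho_\tau>0$. Then
\[
\cJ(\rho)=\rho(\rho_{\tau\tau}\Delta\rho-|\nabla\rho_\tau|^2)-P^2\Delta\rho
-\rho_{\tau\tau}|\nabla\rho|^2-2P\,\nabla\rho\cdot\nabla\rho_\tau .
\]
Suppose also that $H:=P^2-\rho\rho_{\tau\tau}=\rho^2\xi\mu$ is positive. The
function $z=\rho/P=1/\mu$ has $z_\tau=-H/P^2$, so we may regard
$\psi=\tau+z+z\log P$ as a function of $(z,w)$. The chain rule gives
\[
\psi_z=\log P,\qquad\nabla\psi=\nabla\rho/P,\qquad
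H\psi_{zz}=P\rho_{\tau\tau},\qquad HP\,\Delta\psi=-\cJ(\rho).
\]
Hence \eqref{e:MA} becomes the quasilinear equation
\begin{equation}\label{e:toda}
\Delta\psi+e^{G-2\psi_z}\psi_{zz}=0,
\end{equation}
where $G$ is evaluated at $\tau=\psi-z-z\psi_z$. For $G=0$ this is a potential
form of the Toda equation, as expected from~\cite{To}.

\section{The SDE metric of a block}\label{s:block}

In this section $S$ is a block all of whose core curves have positive area.

\subsection{Admissible densities}\label{ss:adm}
In an end put $x=e^{iw}$ and $\zeta=e^{i\alpha w}y$, so that
$s=\operatorname{Im}w$. Near $s=s_0$ we use the coordinates $(\hat
w,\hat\zeta)=(w,\zeta)/s_0$ on the universal cover, with $\hat w$ in a square
of side $1$ centred at $i$. In these coordinates
$V=\mu_e\hat\zeta\del_{\hat\zeta}-(ia/s_0)\del_{\hat w}$. By \eqref{e:sigma},
as $s_0\to\infty$ the domain $B$ converges smoothly to
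\[
M=\{(w,\zeta):\operatorname{Im}w>0,\ |\zeta|\leq\operatorname{Im}w\}.
\]
This is the unit tangent disc bundle of the hyperbolic plane, so
$PSL_2(\R)\times S^1$ acts on it.

We cover the rest of $B$ by finitely many charts. All bounds refer to these
charts, and $C^\infty_b$ means that every derivative is uniformly bounded. We
write $\asymp$ for comparability up to uniform constants. Along a sequence of
points going out an end, $C_b^\infty$ data subconverge to data on $M$. The same
holds for any sequence in $M$, after applying automorphisms. By passing to such
limits, \emph{we may always assume that a supremum is attained}.

\subsubsection{Definition}
A circle-invariant density $\rho\in C^\infty_b$ on $B$ or $M$ is
\emph{admissible} if it is comparable to the distance from the boundary, if
$\eta>0$ in the interior, and if $-\rho'$, $\rho''$ and $\cJ(\rho)$ are
uniformly positive.

\begin{lem}\label{l:back}
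After a constant is added to $\sigma$, the domain $B$ has an admissible density
$\rho_0$.
\end{lem}

\subsubsection{Proof}
We first construct an invariant volume form $\nu_1=\rho_1^{-2}$, near the core
and far out in the ends, for which
\begin{equation}\label{e:nu1}
\eta_1,\quad\mu_1\quad\text{and}\quad\mu_1^2-\xi\mu_1\quad
\text{are uniformly positive.}
\end{equation}
In an end take a constant multiple of $s^{-4}e^h\,dV_{w,\zeta}$, where
$h=|\zeta|^2/s^2$. Then $\eta_1>0$, and in the limit $\mu_1=\mu_e(1+h)$ and
$\mu_1^2-\xi\mu_1=\mu_e^2(1+h^2)$. Along a core curve $\mu_1\to\mu_e$. Near an
isolated fixed point take $\phi_1=|x|^2+|y|^2+\mathrm{const}$.

On a fixed curve of genus $g$, the integral of $\eta_1/2\pi$ for any such form
is $2g-2-d-\sum(\alpha-1)$. This is the area \eqref{e:area}, and so is
positive. Solving Poisson's equation as in \S\ref{ss:transfer}, we make
$\eta_1$ positive along the curve. There $\mu_1=1$ and $\xi\mu_1=0$.

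Now treat the other core orbits in turn, working outwards from the seed. On
each, $\mu_1$ has been prescribed near both extremities, with limits
$\mu_-<\mu_+$. These are positive, because heights start positive and increase.
After shrinking the neighbourhoods of the extremities, the flow takes as long
as we please to pass between them. So we can interpolate with
$0<\xi\mu_1<\mu_1^2$. This determines $\nu_1$ along the orbit, and fixes the
free constant at its upper extremity.

Now $\eta_1$ is positive along every core curve. Add to $\phi_1$ a large
multiple of the squared distance to the core, cut off near isolated fixed
points and in the ends. This makes $\eta_1$ positive in all directions, and
does not change $\mu_1$ on the core. So \eqref{e:nu1} holds on $\{\sigma\leq
-c\}$ for large $c$. We replace $\sigma$ by $\sigma+c$ and rescale the end
charts accordingly.

Let $k$ be smooth, concave and non-increasing, with $k(t)=-t$ for $t\geq-1$ and
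$k$ constant for $t\leq-2$. Put $\rho_0=k(\eps\sigma)\rho_1$. Since $-\log k$ is
convex and non-decreasing, $\eta_0\geq\eta_1$. On the boundary
$\cJ(\rho_0)>0$ by strict pseudoconvexity. Also
\[
\rho_0'=(-\mu_1k+\eps\dot k)\rho_1,\qquad
\rho_0''=\bigl((\mu_1^2-\xi\mu_1)k-2\eps\mu_1\dot k+\eps^2\ddot k\bigr)\rho_1 .
\]
These have the right signs for small $\eps$, since $k\geq1$ where $\ddot
k\neq0$. The same strict inequalities hold in the limit on $M$, so they are
uniform.\qed

\vspace{5pt}
Write $\cR(\rho)=\cJ(\rho)/\rho''$.

\begin{lem}\label{l:max}
If $\rho$ and $f\rho$ are admissible, then $\cR(f\rho)\geq f^2\cR(\rho)$ at a
maximum of $f$. In particular $\cR(\rho)=1$ has at most one admissible solution
on $B$ or on $M$.
\end{lem}

\subsubsection{Proof}
At an interior maximum $\ddb\log f\leq0$, so $\cJ(f\rho)\geq f^3\cJ(\rho)$. On
the boundary these two quantities are equal. Moreover
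\[
(f\rho)''=f\rho''+2(\xi f)\rho'+(\xi^2f)\rho\leq f\rho'' .
\]
Indeed $\xi f=0$ and $\xi^2f\leq0$ at an interior maximum, while $\rho=0$ and
$\xi f\geq0$ at a boundary maximum. Divide the two inequalities.\qed

\begin{thm}\label{t:block}
There is an admissible density $\rho$ on $B$ with $\cJ(\rho)=\rho''$. Along
each end $e$, $\rho/\mu_e$ converges in $C^\infty$, up to the boundary, to the
unique admissible solution $\rho_M$ on $M$ for $V=\zeta\del_\zeta$. The density
$\rho_M$ is invariant under $PSL_2(\R)\times S^1$.
\end{thm}

\subsection{Proof of Theorem~\ref{t:block}}
Only existence needs proof. Indeed, every limit of $\rho/\mu_e$ along an end is
an admissible solution on $M$, so convergence and invariance follow from
uniqueness.

Put $G_t=(1-t)\log\cR(\rho_0)$. We show that the set of $t\in[0,1]$ for which
\begin{equation}\label{e:path}
\cR(\rho)=e^{G_t}
\end{equation}
has an admissible solution is open and closed. It contains $0$. Throughout,
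$\omega=\eta+e^{G_t}\chi$ and $v=\phi-\phi_0$, and $\omega_0$ is the form
$\omega$ at $t=0$.

\subsubsection{Openness}
Let $L$ be the linearization of $\log\cR$ at a solution. On invariant densities
we may replace $\cL_\xi^2$ by $\cL_\xi^2+\cL_{J\xi}^2$. The principal part of
$\cJ(\rho)L\dot\rho$ is then $-2\rho^2\omega\wedge\ddb\dot\rho$. The positive
form $\rho^2\omega$ is bounded, and by \eqref{e:MA} its determinant is
comparable to $(\rho')^2$. So $L$ is uniformly elliptic up to the boundary.

The proof of Lemma~\ref{l:max} gives $L(f\rho)\geq2f$ at a maximum of $f$.
Hence, for $c\geq0$ and $\dot\rho$ vanishing on the boundary,
\[
2\sup|\dot\rho/\rho|\leq\sup|L\dot\rho+c\dot\rho/\rho''| .
\]
The Dirichlet problem for the operator on the right is solvable for large $c$.
By Schauder estimates and continuity in $c$, $L$ is an isomorphism on the
uniform H\"older spaces. Admissibility is an open condition, so the implicit
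function theorem and elliptic regularity give openness.

\vspace{5pt}
For closedness we prove estimates independent of $t$.

\subsubsection{Bounds for $v$ and $\mu$}
Lemma~\ref{l:max} bounds $|v|$. Admissibility gives $0\leq\xi\mu\leq\mu^2$, and
we have $2(\mu-\mu_0)=\xi v$ and $\mu_0\asymp\max(1,|\sigma|^{-1})$.

The backward flow of $\xi$ stays in $B$, and $\mu$ does not increase along it.
Averaging over a long time gives $\mu\geq\inf\mu_0$. The forward flow reaches
the boundary in time $|\sigma|$. Since $1/\mu$ vanishes there and
$|\xi(1/\mu)|\leq1$, we get $\mu\geq|\sigma|^{-1}$. Finally, flowing forward
for time $h=\min(1,|\sigma|/2)$ gives $h\mu\leq\int_0^h\mu_0+\sup|v|\leq C$.
Thus $\mu\asymp\mu_0$.

\subsubsection{The second-order estimate}
Around each interior point take a coordinate ball whose radius is a small
multiple of $\rho_0$, and rescale it to unit size. Multiply $V$ and $\rho$ by
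the constant which makes $\mu_0=1$ at the centre. This does not change $\omega$
or the equation. In these balls $V$, $G_t$, $\phi_0$ and $\omega_0$ are bounded
in $C^\infty$, $\omega_0$ is uniformly positive, $\mu\asymp1$, and $\phi$ is
bounded and plurisubharmonic. The equation reads
\begin{equation}\label{e:det}
\log\det(g_{j\bar k})=\phi+2\log\mu+G_t+\mathrm{const},\qquad
g_{j\bar k}=\phi_{j\bar k}+c_{j\bar k},
\end{equation}
where $e^{-\phi}c_{j\bar k}$ is bounded in $C^\infty$.

Let $\Lambda$ be the supremum over $B$ of the eigenvalues of $\eta$ relative to
$\omega_0$. Suppose that $\Lambda\to\infty$ for a sequence of solutions. Then
\begin{equation}\label{e:grad}
|d\phi|^2=o(\Lambda).
\end{equation}
Otherwise, dilating the coordinates by $\Lambda^{1/2}$ and using the bound on
the laplacian, we would obtain as a $C^1$ limit a non-constant bounded
plurisubharmonic function on $\C^2$. (Compare~\cite{DK}.)

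Fix a large $\kappa$. Choose a point and a direction $\del_1$ which maximize
\[
Q=\log\phi_{1\bar1}-\log g^0_{1\bar1}-\kappa v,
\]
using linear coordinates in which the matrix $g^0$ of $\omega_0$ is the identity
at that point. There $\lambda:=\phi_{1\bar1}\geq c_\kappa\Lambda$. Since $\det
g\asymp1$ and the dimension is two, both $g$ and $g^{-1}$ have trace comparable
to $\lambda$. From $dQ=0$ and \eqref{e:grad},
\[
|d\phi_{1\bar1}|=o(\lambda^{3/2}),\qquad
T:=g^{j\bar k}\phi_{1\bar1j}\phi_{1\bar1\bar k}=o(\lambda^4).
\]
Since $\mu=V\phi+\operatorname{div}V$ is real and $V$ is holomorphic, we have
$\mu_{\bar1}=O(\lambda)$ and $\mu_{1\bar1}=V\phi_{1\bar1}+O(\lambda)$. Also
$\del_1c_{j\bar k}=o(\lambda^{1/2})$ and $\del_1\del_{\bar1}c_{j\bar
k}=O(\lambda)$. Applying $\del_1\del_{\bar1}$ to \eqref{e:det} therefore gives
\[
g^{j\bar k}\phi_{1\bar1j\bar k}\geq|\del_1g|_g^2-C\lambda^2 .
\]
Here and below $C$ is independent of $\kappa$, once $\Lambda$ is large. By the
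Cauchy--Schwarz inequality,
\[
|\del_1g|_g^2\geq
\frac{g^{j\bar k}\,\del_1g_{j\bar1}\,\overline{\del_1g_{k\bar1}}}{g_{1\bar1}}
\geq\frac{T-o(\lambda)T^{1/2}}{\lambda+O(1)}=\frac T\lambda-o(\lambda^2).
\]
Hence $g^{j\bar k}(\log\phi_{1\bar1}-\log g^0_{1\bar1})_{j\bar k}\geq
-C\lambda$. On the other hand $\omega-\ddb v=\eta_0+e^{G_t+v}\chi_0\geq
c\,\omega_0$, so $-g^{j\bar k}v_{j\bar k}\geq c'\lambda-2$. At the maximum we
obtain $0\geq(\kappa c'-C)\lambda-2\kappa$, which is absurd if $\kappa c'>C$.

So $\Lambda$ is bounded, and $\omega\asymp\omega_0$.

\subsubsection{Higher estimates}
In the rescaled balls $\phi$ is now bounded in $C^{1,\gamma}$. So $c_{j\bar k}$
and the right side of \eqref{e:det} are bounded in $C^\gamma$. For such data,
bounds on $\phi$ and its laplacian imply an interior $C^{2,\gamma'}$
bound~\cite{TWWY}. Schauder theory then bounds all derivatives. This controls
$\rho$ away from the boundary, and gives $|d\rho|\leq C$ in the original
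charts.

Near the boundary we use \S\ref{ss:leg}. There $P=\mu\rho\asymp1$,
$z\asymp\rho_0$ and $-z_\tau=\omega(\xi,J\xi)/\mu^2\asymp1$. So $\psi$ is
defined on half-balls of uniform size in $\{z\geq0\}$ and has bounded gradient.
Its boundary value is the smooth function whose graph is $\del B$. Equation
\eqref{e:toda} is thus uniformly elliptic, with coefficients depending smoothly
on $(z,w,\psi,d\psi)$. The estimate of Ladyzhenskaya and Ural'tseva
\cite[Chapter~13]{GT}, which is local, bounds $\psi$ in $C^{1,\gamma}$ up to
$z=0$. Schauder theory again bounds all derivatives. We recover
$\rho=ze^{\psi_z}$ and $\tau=\psi-z-z\psi_z$, with $\tau_z\leq-1$. Hence $\rho$
is bounded in $C^\infty_b(B)$.

\subsubsection{Admissibility in the limit}
We have $\rho\asymp\rho_0$ and $-\rho'=\mu\rho\asymp1$. It remains to bound
$\rho''$ from below. Then $\cJ(\rho)$ is bounded below by \eqref{e:path}, and
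so $\eta$ stays positive in any limit.

If there is no such bound, we obtain a limiting solution on $B$ or $M$ with
$\omega>0$ and $\rho''\geq0$, for which $\rho''$ has a zero. There is no zero
on the boundary, where $\cJ(\rho)=(\rho/\rho_0)^3\cJ(\rho_0)>0$. There is none
at a fixed point, where $\rho''=\mu^2\rho$. Near any other point
$W=\psi_{zz}$ is a positive multiple of $\rho''$. Differentiating
\eqref{e:toda} twice gives the linear elliptic equation
\[
\Delta W+(e^{G_t-2\psi_z}W)_{zz}=0 .
\]
By the strong maximum principle the zero set of $\rho''$ is open. It is also
closed, which contradicts connectedness. This proves closedness, and
Theorem~\ref{t:block}.\qed

\section{Proof of Theorem~\ref{thma}}\label{s:glue}

Suppose that $c_1(X)<0$, and take the assembly of Proposition~\ref{p:dec}. All
its core curves have positive area. Theorem~\ref{t:block} and
Lemma~\ref{l:conn} give a connection on the domain of each block, with a
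definite pole and with $\cE=0$.

\subsection{Necks}
Let $R$ be large, $T=R^2$ and $\ell(s)=(T/\pi)\sin(\pi s/T)$. For a pair of
ends with slopes $\pm\alpha$ define
\[
N=\{(x,y):0<s<T,\ |x|^\alpha|y|\leq\ell(s)\}.
\]
The hyperbolic metric of the strip $0<\operatorname{Im}w<T$ is $|dw|^2/\ell^2$.
So in the coordinates $(w,\zeta)$ the universal cover of $N$ is a unit tangent
disc bundle, isomorphic to $M$. The deck transformation
$(w,\zeta)\mapsto(w+2\pi,e^{2\pi i\alpha}\zeta)$ lies in $PSL_2(\R)\times S^1$.
Hence $\rho_M$ descends to $N$, and gives a connection there with $\cE=0$. In
the coordinates
\[
x'=e^{-T}/x,\qquad y'=e^{-\alpha T}y,
\]
the neck has the same description with $-\alpha$ in place of $\alpha$.

Truncate the blocks at $s=4R$. Identify the region $R\leq s\leq4R$ in one end
with the same region of $N$, by rescaling $y$ so that the boundaries match. Do
the same for the partner end, using $(x',y')$, and keep only the part $R\leq
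s\leq T-R$ of $N$. The result $X_R$ is the manifold of the assembly, so it is
diffeomorphic to $\oX$. We glue the $SO(3)$-bundles using the trivializations
given by $x^{-1}dx\wedge dy$, and interpolate between the connections with a
fixed cut-off function of $s/R$. Call the result $A_R$. Along the ends and
necks let $\hat y$ be $y$ rescaled to the unit disc, and take $u=1-|\hat y|^2$.

Along the ends and necks we use charts as in \S\ref{ss:adm}, centred at points
$w=is_j$ and rescaled by $\ell(s_j)$, where $s_{j+1}=s_j+\ell(s_j)/4$. Let
$U_j$ and $U_j'$ be the parts of the cover lying over the squares of sides $1$
and $1/2$. We also include among the $U_j'\Subset U_j$ two fixed truncations of
each block. Every $U_j$ is connected and meets the boundary.

The forms $uA_R$ are bounded in $C^\infty$ in these charts, uniformly in $R$.
On the overlaps $\ell/s\to1$ and $\varrho/s\to1$. By Theorem~\ref{t:block} and
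the last sentence of Lemma~\ref{l:conn}, both connections there converge to the
connection of $\rho_M$. (In passing to the trivialization of a chart, both
undergo the same gauge transformation.) So for large $R$, $A_R$ has a uniformly
definite pole. The error $\cE(A_R)$ is supported in a bounded number of charts,
and tends to zero in $C^\infty$.

Define $\|\Psi\|_k^2=\sum_j\|\Psi\|^2_{H^k(U_j)}$. Then $\|\cE(A_R)\|_3\to0$.
The chart $U_j$ covers its image about $\ell(s_j)$ times, as does $U_j'$. Hence
using $U'_j$ gives uniformly equivalent norms. For the same reason
$\|\cdot\|_0$ is uniformly equivalent to the $L^2$ norm of a smooth measure
$dm$ which equals $\ell^{-1}ds\,d(\arg x)\,d^2\hat y$ along the ends and necks.
In each chart $dm$ is a constant multiple of a uniformly smooth and positive
density.

\subsection{The linear estimate}
Let $D$ be the linearization of $\beta\mapsto\cE(A_R+\beta/u)$ at $0$. Let
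$D^*$ be its formal adjoint, for the measure $dm$ and the pointwise norms
determined by $\Phi$. By \eqref{e:E}, both have coefficients bounded in
$C^\infty$ up to the boundary. The principal part of $D\beta$ is
$2(\Phi_i\wedge d\beta_j)_0$. So the symbol of $D^*$ at a covector $\varpi$ is,
up to a constant,
\[
\Psi\longmapsto\Bigl(*\,\bigl(\varpi\wedge\textstyle\sum_j\Psi_{ij}\Phi_j\bigr)
\Bigr)_{i=1,2,3}.
\]
It is injective because the $\Phi_j$ are a basis of self-dual forms. When
$\cE=0$ they are orthogonal and of equal length, and then $DD^*$ has scalar
principal symbol.

\begin{prop}\label{p:lin}
There is a constant $C$ such that, for all large $R$ and all $\Psi$ vanishing
on $\del X_R$, we have $\|\Psi\|_0\leq C\|D^*\Psi\|_0$.
\end{prop}

\subsubsection{Proof}
We claim that for each $\eps>0$ there is $C_\eps$ such that, for all large $R$
and all $j$,
\begin{equation}\label{e:local}
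\|\Psi\|^2_{L^2(U'_j)}\leq\eps\|\Psi\|^2_{L^2(U_j)}
+C_\eps\|D^*\Psi\|^2_{L^2(U_j)} .
\end{equation}
Summing over $j$, with $\eps$ small, then proves the proposition.

Suppose that \eqref{e:local} fails. Then there are $R_n\to\infty$, charts
$U'_n\Subset U_n$, and sections $\Psi_n$ of norm $1$ in $L^2(U_n')$ which are
bounded in $L^2(U_n)$ and satisfy $D^*\Psi_n\to0$. Passing to a subsequence, the
charts and coefficients converge, and $\cE=0$ in the limit. By G\aa rding's
inequality the $\Psi_n$ are locally bounded in $H^1$, up to the boundary. So a
subsequence converges to a nonzero $\Psi$ which has zero boundary value and
satisfies $D^*\Psi=0$.

Extend the coefficients smoothly across the boundary, keeping the $\Phi_j$
orthogonal and of equal length. Extend $\Psi$ by zero. It still solves
$D^*\Psi=0$, hence $DD^*\Psi=0$. This is a second-order elliptic system with
smooth coefficients and scalar principal symbol. By Aronszajn's
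theorem~\cite{Ar}, a solution on a connected set which vanishes on an open
subset is zero. This is a contradiction.\qed

\subsection{Completion of the proof}
The operator $DD^*$ is strongly elliptic. By Proposition~\ref{p:lin} its
Dirichlet problem is uniquely solvable, with $\|\Psi\|_0\leq C\|DD^*\Psi\|_0$.
Summing the local elliptic estimates over the charts gives
\[
\|\Psi\|_5\leq C\|DD^*\Psi\|_3,
\]
with $C$ independent of $R$. By \eqref{e:E},
\[
\cE(A_R+u^{-1}D^*\Psi)=\cE(A_R)+DD^*\Psi+\mathcal N(\Psi),
\]
where $\mathcal N$ is a polynomial in the $2$-jet of $\Psi$ with no constant or
linear terms. Its coefficients are uniformly bounded in $C^\infty$. Since $H^3$
is an algebra in dimension four,
\[
\|\mathcal N(\Psi_1)-\mathcal N(\Psi_2)\|_3\leq
C(\|\Psi_1\|_5+\|\Psi_2\|_5)\|\Psi_1-\Psi_2\|_5
\]
on the unit ball. For large $R$, the contraction mapping principle gives a
solution of $\cE(A_R+u^{-1}D^*\Psi)=0$ with zero boundary value and
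$\|\Psi\|_5\leq C\|\cE(A_R)\|_3$.

This solution is small in $C^{2,\gamma}$. So the equation is strongly elliptic
at $\Psi$, and $\Psi$ is smooth up to the boundary. Also the corrected
connection still has a definite pole. By \S\ref{ss:pole} it defines an AH SDE
metric on the interior of $X_R\cong\oX$. This proves Theorem~\ref{thma}.\qed

\section{Proof of Theorem~\ref{thmb}}\label{s:orb}

Take the assembly of Proposition~\ref{p:dec}. Its core curves of area zero are
compact, and each is homologous to a $(-2)$-curve of $X$. By adjunction in
their blocks, they are themselves $(-2)$-curves. We first show that every
$(-2)$-curve $C$ of $X$ occurs in this way.

\subsection{The thread of a $(-2)$-curve}
Consider the assembly at the end of \S\ref{sss:point}. By Lemma~\ref{l:share}
and \eqref{e:heights}, a marked orbit in a cable block has $r_{\rm out}>r_{\rm
in}$, and $r_{\rm out}>2r_{\rm in}$ if its share is at most $1/2$.

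Follow a neutral end of the block of $C$ back through the cable blocks, to an
orbit which starts at a fixed point. Since $C$ is smooth, all the knots
encountered are trivial. The last orbit has positive area, so its parameter $r$
exceeds $1$. But by \eqref{e:excess} the parameters of the neutral ends of $C$
have sum less than $2$. So there is at most one such end. If there is none, $C$
is a compact fixed curve. If there is one, all the parameters encountered lie
in $(1,2)$. Hence every orbit encountered in a cable block has share greater
than $1/2$, and so has winding number one. Thus the thread of $C$ is closed.

If this thread stops on a fixed disc which is later transferred, its last orbit
acquires a share greater than $1/r>1/2$. Now a closed thread can be opened only
by the transfer of another orbit of winding number one from a block through
which it passes. That block has $p=1$, so by \eqref{e:stuck} it has undergone
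no transfer of type (b), and the thread of $C$ has share greater than $1/2$ in
it. The other orbit has negative area $n-1-\mu_e$, so its share exceeds
$\mu_e/(\mu_e+1)>1/2$. This contradicts Lemma~\ref{l:share}.

The thread of $C$ therefore remains closed, with area zero. At the end of
\S\ref{sss:hyp} all non-compact core curves have positive area. So the thread
is a single compact core curve.

\subsection{Contraction}
The core curves of area zero thus have the same intersection matrix as the
$(-2)$-curves of $X$. Contract them in their blocks. This produces the required
rational double points $\C^2/\Gamma$, as fixed points of the action. The
contraction is crepant. So the value of $\mu$ at each new point is the common
height of the fixed points above it, which is positive, and the areas of the
remaining core curves are unchanged.

All remaining areas are positive. In Lemma~\ref{l:back} take
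$\phi_1=|x|^2+|y|^2+\mathrm{const}$ in a linearizing orbifold chart at each
singular point. The rest of \S\ref{s:block} and \S\ref{s:glue} applies without
change, since the finitely many singular points lie in the interiors of the
blocks and the estimates may be made in orbifold charts. We obtain an AH SDE
orbifold whose minimal resolution is the manifold of the assembly. This proves
Theorem~\ref{thmb}.\qed

\end{document}
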